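\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\St}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf\large The planar Brownian trace is finitely ramified}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B$ be a Brownian motion in $\mathbb{R}^{2}$. We show that, with probability one, any two disjoint closed subsets of $B[0,1]$ can be separated in $B[0,1]$ by removing finitely many local cut points. It follows that any two complementary components of the trace are joined by an arc which meets the trace in finitely many points, and that the set of double points is totally disconnected. This answers questions of Werner and Burdzy, including two of the open problems in the book of M\"orters and Peres. The proof compares Brownian excursions with level sets of the Gaussian free field.
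\end{abstract}

\section{Introduction and Main Results}
\subsection{Introduction}
Let $B$ be a planar Brownian motion. A time $s\in(0,1)$ is a cut time, and $B(s)$ is a cut point, if
\[
B[0,s)\cap B(s,1]=\emptyset .
\]
Burdzy \cite{Bu1} proved that cut points exist. By Lawler \cite{La1} and Lawler, Schramm and Werner \cite{LSW}, they form a set of dimension $3/4$. To study the geometry of the path near such a point, Shiraishi \cite{Sh1} constructed two-sided random walks conditioned not to intersect. More recently, the Minkowski content of the cut points was constructed in \cite{HLLS} and obtained as a scaling limit in \cite{GLPS}. For exponents of graph distances on Brownian traces, see \cite{BH,Sh2}.

These results say little about how much of the trace is governed by its cut points. The trace has dimension $2$ and contains points of infinite multiplicity, around which small annuli are crossed a very large number of times. It is conceivable that such thick parts hold together and cannot be taken apart by removing finitely many points. Call a component of $\mathbb{R}^2\setminus B[0,1]$ a \emph{hole}. The following questions ask whether this happens.
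\begin{itemize}
\item[(i)] Can one travel from any hole to any other hole, passing through only finitely many points of $B[0,1]$?
\item[(ii)] Is the set of double points of $B$ totally disconnected?
\item[(iii)] Is the set of points of $B[0,1]$ which lie on the boundary of no hole totally disconnected?
\end{itemize}
Question (i) is due to Werner. Questions (i) and (ii) appear in the list of open problems in \cite{MP}, and (i) and (iii) in Burdzy's list \cite{Bu2}. As far as we know, all three have remained open.

The closest results concern other models. For the bubbles of SLE$_\kappa$, Gwynne and Pfeffer \cite{GP} proved the analogue of (i) when $\kappa\in(4,\kappa_0]$, with $\kappa_0\approx5.62$, while Liu and Zhuang \cite{LZ} showed that it fails for $\kappa$ close to $8$. Hence conformal invariance and a dense set of local cut points do not decide the matter. In the direction of (ii), Aru, Papon and Powell \cite{APP} proved that the thick points of the Gaussian free field are totally disconnected.

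In this paper we answer (i), (ii) and (iii) affirmatively. All three follow from Theorem \ref{main}, which states that \emph{every} point of the trace has arbitrarily small neighborhoods with finite boundary.

The difficulty is that the chance of finding a cut in a given annulus deteriorates with the number of crossings, so an argument that treats the scales independently fails at thick points. We proceed as follows. If the theorem is false, the trace contains a continuum of points having no small neighborhoods with finite boundary. We call such a continuum solid. Replace $B$ by a Poisson process of boundary excursions of intensity $t^2$, and call $t$ subcritical if its solid continua stay away from the boundary. Add a critical loop soup, so that the total occupation field is $\phi^2/2$ for a Gaussian free field $\phi$. Outside a cluster of $\{\phi>t\}$, the paths again form a Poisson process of excursions of intensity $t^2$. So if $t$ is subcritical, a solid continuum cannot leave such a cluster. In a strip of height $\pi$, this bounds the probability of a solid crossing of length $n$ by $Ce^{-n}$. The loops help the cluster but play no part in the solid continuum, and we use this slack to improve the bound to $Ce^{-(1+\gamma)n}$. An exponent larger than $1$ implies in turn that slightly larger intensities are subcritical. Thus every $t$ is subcritical. A solid continuum must then lie in arbitrarily high level sets of $\phi$, which is impossible.

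The argument relies on Lupu's isomorphism \cite{Lu,ALS} and on Werner's Markov property of loop soups \cite{We}. The Gaussian computation in Section \ref{sec:coupling} is a form of the exploration martingale of \cite{LW,DW}. The idea of obtaining a strict inequality from an enhancement goes back to Aizenman and Grimmett \cite{AG}.

The letters $c,C$ denote positive finite constants which may vary from line to line.

\subsection{Framework and Main results}
We identify $\mathbb{R}^2$ with $\mathbb{C}$. A \emph{continuum} is a compact connected set with more than one point. A set $\Gamma\subset\mathbb{C}$ is \emph{finitely ramified} (regular, in Menger's terminology) if each of its points has arbitrarily small relatively open neighborhoods whose boundary in $\Gamma$ is finite. A point $p\in\Gamma$ is a \emph{local cut point} if some punctured neighborhood of $p$ in $\Gamma$ is the disjoint union of two relatively open sets, both accumulating at $p$.

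Let $B^1,\dots,B^m$ be independent planar Brownian motions with arbitrary starting points, and let
\[
\T=B^1[0,1]\cup\dots\cup B^m[0,1].
\]
A point $p\in\T$ is \emph{simple} if $B^i(s)=p$ for exactly one pair $(i,s)$, and \emph{multiple} otherwise. Holes are the components of $\mathbb{C}\setminus\T$.

\begin{thm}\label{main}
With probability one, $\T$ is finitely ramified. More precisely, every point of $\T$ has arbitrarily small relatively open neighborhoods whose boundary consists of finitely many local cut points, each of which is simple and lies on the boundary of a hole.
\end{thm}

By compactness, any two disjoint closed subsets of $\T$ are separated by finitely many such points. In particular, $\T$ contains no homeomorphic copy of the Sierpi\'nski carpet.

\begin{cor}\label{cor}
With probability one, the following hold.
\begin{itemize}
\item[(i)] For every connected open set $D$ and all distinct $x,y\in D\setminus\T$, there is a Jordan arc in $D$ from $x$ to $y$ which meets $\T$ in a finite set. In particular, the graph of holes, two holes being adjacent when their boundaries meet, is connected.
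\item[(ii)] The set of multiple points of $\T$ is totally disconnected. In particular, so is the intersection of two independent Brownian traces.
\item[(iii)] The set of points of $\T$ which lie on the boundary of no hole is totally disconnected.
\end{itemize}
\end{cor}

Section 2 collects the facts that we use from topology, Brownian motion and loop soups. Section 3 contains the crossing estimates and shows that all intensities are subcritical. Theorem \ref{main} and Corollary \ref{cor} are deduced in Section 4.

\section{Known Results}

\subsection{Plane topology}
We often use the boundary bumping theorem: if $U$ is a proper subset of a continuum $K$, then the closure of each component of $U$ meets the boundary of $U$ in $K$. We also use that a continuum which crosses a vertical slab or an annulus has a subcontinuum which crosses it and stays in its closure. These facts and the next one can be found in \cite{Wh1}.

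\begin{prop}[Plane separation theorem, {\cite[Chapter VI]{Wh1}}]\label{sep}
Let $F\subset\mathbb{C}$ be compact and $F'\subset\mathbb{C}$ closed, with $F\cap F'$ totally disconnected. If $z\in F\setminus F'$ and $z'\in F'\setminus F$, then some Jordan curve $J$ separates $z$ from $z'$ and satisfies $J\cap(F\cup F')\subset F\cap F'$.
\end{prop}

For $\Gamma\subset\mathbb{C}$ and $\eps>0$, let $I_\eps(\Gamma)$ be the set of $x\in\Gamma$ which have no relatively open neighborhood of diameter less than $\eps$ with finite boundary in $\Gamma$. This set is closed in $\Gamma$. It increases when $\Gamma$ increases and when $\eps$ decreases. Whether $x\in I_\eps(\Gamma)$ depends only on the part of $\Gamma$ within distance $\eps$ of $x$.

We say that a continuum $K$ is \emph{solid for} $\Gamma$ if $K\subset I_\eps(\Gamma)$ for some $\eps>0$. This property passes to subcontinua and is preserved when $\Gamma$ is enlarged. It depends only on $\Gamma$ in an arbitrarily small neighborhood of $K$, and is invariant under homeomorphisms of such a neighborhood. The following is classical.

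\begin{lem}\label{menger}
A compact set $\Gamma$ with no solid continuum is finitely ramified.
\end{lem}
\begin{proof}
Suppose that $x\in I_\eps(\Gamma)$. The compact set $I_{\eps/4}(\Gamma)$ is totally disconnected, so $x$ has an open neighborhood $V$ in $\Gamma$ of diameter less than $\eps/4$ whose boundary misses $I_{\eps/4}(\Gamma)$. Cover $\partial V$ by finitely many open sets which meet $\partial V$, have diameter less than $\eps/4$ and have finite boundary. Their union with $V$ has diameter less than $\eps$ and finite boundary, a contradiction.
\end{proof}

The random sets $\Gamma$ below are locally finite unions of paths, hence locally compact and locally connected. For such sets the $n$-arc theorem \cite{Wh2} expresses $x\in I_\eps(\Gamma)$ through the existence, for each $n$, of $n$ arcs from $x$ that are otherwise disjoint. The existence of a solid continuum in a given position is therefore an analytic event. We work with completed probability spaces.

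\subsection{Brownian excursions and intersection exponents}
Let $D\ne\mathbb{C}$ be a simply connected domain and $\mu_D$ the measure on Brownian excursions from $\partial D$ to $\partial D$; see \cite[Chapter 5]{La2}. It is conformally invariant up to time change and has the strong Markov property. The excursions that meet a compact subset of $D$ have finite mass. We normalize $\mu_D$ so that their first entrance points are distributed according to half the equilibrium measure of that set.

For $a\ge0$, let $\Xi_a^D$ be a Poisson process of intensity $a^2\mu_D$, and let $\Gamma^D_a\subset D$ be the union of its excursions. By local finiteness,
\begin{equation}\label{local}
K\text{ is solid for }\Gamma^D_a\iff K\text{ is solid for the union of the excursions that meet }K .
\end{equation}
We omit $D$ when it is the strip $\St=\mathbb{R}\times(0,\pi)$, and write $P_a$ for the law of $\Xi_a$. By \emph{line $x$} we mean $\{x\}\times(0,\pi)$, and by \emph{slab $I$} we mean $I\times(0,\pi)$. Separation of variables in the strip gives, for $\ell\ge1$,
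\begin{equation}\label{strip}
\mu(\omega\text{ meets lines $0$ and $\ell$})\le Ce^{-\ell},\qquad
\sup_{\operatorname{Re}z=0}P^z(B\text{ hits line $\ell$ before }\partial\St)\le Ce^{-\ell}.
\end{equation}

Let $X$ be the excursion in $\St$ from $-\infty$ to $+\infty$, that is, the logarithm of the half-plane excursion from $0$ to $\infty$. It is the Doob transform of Brownian motion by $e^x\sin y$, so its real part is a Brownian motion with unit drift. As an unparametrized curve, its law is invariant under horizontal translations.

\begin{prop}[\cite{Vi}]\label{beads}
With probability one, $X$ has uncountably many cut times.
\end{prop}

\begin{prop}[\cite{LSW}]\label{exponents}
Run $j+l$ independent Brownian motions from the circle of radius $\eps$ about the origin to the unit circle. Uniformly in the starting points, the probability that the first $j$ paths are disjoint from the other $l$ is at most $\eps^{\xi(j,l)-o(1)}$, where $\xi(2,2)=35/12$ and $\xi(1,3)=(13+\sqrt{73})/8$. Both exponents exceed $2$.
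\end{prop}

\subsection{Loop soups and the free field}
Consider a rectangle in $\delta\mathbb{Z}^2$ with unit conductances, viewed as a metric graph, so that edges are segments. Let $\partial$ be its set of boundary vertices. For a finite set $V\supset\partial$ of points, let $\nu^V_{xy}$ be the measure on excursions of the metric graph Brownian motion from $x\in V$ to $y\in V$ which otherwise avoid $V$. It is normalized so that the direct crossings of an edge with both ends in $V$ have mass equal to its conductance. For $u:V\to[0,\infty)$, the \emph{excursion process off $V$ with boundary values $u$} is the Poisson process of unoriented paths with intensity $\frac12\sum_{x,y}u(x)u(y)\nu^V_{xy}$.

\begin{prop}\label{iso}
Let $\phi$ be the metric graph Gaussian free field with boundary values $u\ge0$ on $\partial$. Take the excursion process off $\partial$ with boundary values $u$, and an independent soup of loops avoiding $\partial$ with the critical intensity $1/2$.
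\begin{itemize}
\item[(i)] {\rm(\cite{Lu}, \cite{ALS})} These objects can be coupled so that the total occupation field of the loops and excursions is $\phi^2/2$. The field does not vanish in the interior of the range of any of these paths.
\item[(ii)] {\rm(\cite{Lu})} Let $S$ be the closure of the set of points joined in $\{\phi>t\}$ to a given part of $\partial$. Given $S$ and $\phi|_S$, the field off $S$ is a free field with boundary values $\phi|_{S\cup\partial}$.
\item[(iii)] {\rm(\cite{We})} Let $V\supset\partial$ be a deterministic set of vertices of a finite subdivision of the graph. Cut the loops that meet $V$, and all the excursions, at their visits to $V$. Given $|\phi|$ on $V$, the resulting pieces have the law of the excursion process off $V$ with boundary values $|\phi|$, conditioned on every vertex of $V\setminus\partial$ being an endpoint an even number of times. Here only pieces which traverse an edge are counted.
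\end{itemize}
\end{prop}

Part (iii) is stated in \cite{We} for loop soups. Boundary excursions are included by identifying $\partial$ to one vertex, multiplying the conductances at $x\in\partial$ by a constant times $u(x)$, compensating by killing, and conditioning on the occupation time of that vertex.

We take $\delta\in\pi/\mathbb{N}$ and let $\St_\delta$ be the lattice rectangle approximating $[-1/\delta,1/\delta]\times[0,\pi]$. Limits of closed sets are Hausdorff limits in $\overline\St\cup\{\pm\infty\}$.

\begin{prop}[see \cite{ALS}]\label{conv}
Let $V_\delta\supset\partial$ be connected vertex sets of subdivisions of $\St_\delta$ which converge to a set $V$, and let $O$ be a component of $\St\setminus V$. Then $O$ is simply connected, and the trace of the excursion process off $V_\delta$ with constant boundary values $t$ converges in law to $\Gamma^O_t$, locally in $O$.
\end{prop}

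Indeed, inside a smooth compact subset of $O$ this trace consists of a Poisson number of killed walks started from the equilibrium measure. Both this measure and the killed walks converge, by Donsker's theorem and the Beurling estimate.

\section{Estimates of crossing probabilities}

\subsection{Preliminary}
We call $a\ge0$ \emph{subcritical} if, with probability one, for every compact $F\subset D$ the union of the solid continua of $\Gamma^D_a$ that meet $F$ is relatively compact in $D$. By conformal invariance this does not depend on $D$. If $a$ is subcritical, then so is every smaller value. This section is devoted to the following statement.

\begin{prop}\label{goal}
Every $a\ge0$ is subcritical.
\end{prop}

For a compact interval $I$ and $h\in[0,1]$, let $A(I,h)$ be the event that a solid continuum of $\Gamma_a$ contained in $I\times[h,\pi-h]$ meets both vertical sides of this rectangle. Write $A(n,h)=A([0,n],h)$ and $A(n)=A(n,0)$. Solid continua are compact subsets of the open strip, so $A(n)=\bigcup_{h>0}A(n,h)$.

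The \emph{width} of a connected set is the length of its projection on the real axis. To each excursion of width greater than $k$, attach the smallest interval with integer endpoints whose interior contains the closure of its projection. Let $W_k$ be the union of these intervals. For a given $n$, let $N_k$ be the number of them that meet $[0,n]$, and let $w_k$ be the length of $W_k\cap[0,n]$. The parameters $n$ and $k$ are positive integers. We fix $a_*<\infty$ and, unless stated otherwise, allow constants to depend on it.

\subsection{Long excursions}
By \eqref{strip}, long excursions cover a length $n$ at a cost of about $e^{-n}$. We show that a solid crossing along them is exponentially more expensive. This is where cut points enter.

\begin{lem}\label{cover}
Let $\theta\in(0,1)$, $\eps>0$ and $C_0\ge1$. If $k$ is large enough, then $E_a[C_0^{N_k}e^{\theta w_k}]\le e^{\eps n}$ for all $a\le a_*$ and $n\ge1$.
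\end{lem}
\begin{proof}
Bound $w_k$ by the sum of the lengths of the $N_k$ intervals. By the exponential formula for Poisson processes and \eqref{strip}, the logarithm of the expectation is at most
$CC_0a_*^2\sum_{\ell\ge k}(n+\ell)e^{-(1-\theta)\ell}$.
\end{proof}

\begin{lem}\label{bridge}
For every large $L$ there exist $r,p_0>0$ with the following property. Let $\omega$ be a Brownian motion started at any point of line $0$ and conditioned to exit $(-L,L)\times(0,\pi)$ at any given point of line $L$. With probability at least $p_0$, the part of $\omega$ in slab $[1,L-1]$ stays at distance more than $r$ from $\partial\St$, and no solid continuum of the trace of $\omega$ crosses slab $[2,L-2]$.
\end{lem}
\begin{proof}
The event depends only on $\omega$ between its first visit to line $1$ and its last visit to line $L-1$. By the boundary Harnack principle, the laws of this portion for different endpoints are comparable up to constants. It is therefore enough to show, for one choice of endpoints, that the second requirement has positive probability. We can then take $r$ small.

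Consider the middle part of a path, from its first visit to line $L/4$ to its first visit to line $3L/4$. Let $H$ be the event that this part stays to the right of line $L/8$ and has uncountably many cut times $s$ such that it is to the left of line $5L/8$ before $s$ and to the right of line $3L/8$ after $s$. By Proposition \ref{beads} and translation invariance, $X$ has uncountably many cut times in slab $[L/2-1,L/2+1]$ with a positive probability independent of $L$. The probability that $X$ moves back a distance $L/8-1$ after hitting a given line tends to $0$ as $L\to\infty$. So for large $L$, the event $H$ has positive probability for $X$. By absolute continuity the same holds for $\omega$, and we may further require that $\omega$ stays to the right of line $5L/8$ after its middle part.

The times $s$ are then cut times of $\omega$. Since they are uncountably many, one of them is a limit of others, $s_j\uparrow s$ and $s'_j\downarrow s$. Remove from the trace the part of $\omega$ up to time $s_j$ and the part from time $s_j'$ on. What remains is a neighborhood of $\omega(s)$, contained in $\omega[s_j,s_j']$, with boundary in $\{\omega(s_j),\omega(s'_j)\}$. Hence $\omega(s)$ belongs to no solid continuum. On the other hand, line $2$ is visited only before $s$ and line $L-2$ only after $s$. So every continuum in the trace which joins these lines contains $\omega(s)$.
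\end{proof}

\begin{lem}\label{long}
For every $\ell_0$ there exist $\eta>0$, $k_0$ and $C$ such that the following holds. If $a\le a_*$ and $P_a(A(\ell_0,h))\le1/2$, then for all $k\ge k_0$ and all $n$,
\[
P_a\big(A(n,h),\ w_k\ge(1-\eta)n\big)\le Ce^{-(1+\eta)n}.
\]
\end{lem}
\begin{proof}
We may assume that $n$ is large. Fix a large $L\ge\ell_0+4$, and consider the lines at multiples of $L$ and the slabs between them. Put $m=\lfloor n/L\rfloor$. Cut each excursion when it first hits one of these lines, and then whenever it hits a line different from the last one visited. A piece between two successive cuts is a \emph{step} across the corresponding slab. Let $\mathcal G$ be generated by the sequences of cutting points of the excursions which make at least one step. Given $\mathcal G$, the steps are independent conditioned Brownian motions as in Lemma \ref{bridge}, and the excursions without steps form an independent Poisson process.

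Let $N$ be the total number of steps across the $m$ slabs in $[0,mL]$. By \eqref{strip} and the Markov property, the excursions making at least $i$ such steps have mass at most $m(Ce^{-L})^i$. For large $L$ this gives $E_ae^{0.999LN}\le e^m$, and hence
\begin{equation}\label{steps}
P_a(N>1.01m)\le Ce^{-1.005n}.
\end{equation}

Call a slab \emph{plain} if it and its two neighbors are each crossed by exactly one step, and these three steps belong to the same excursion. Suppose that slab $[0,L]$ is plain and is crossed from left to right. Apart from excursions without steps, only the steps across $[0,L]$ and $[L,2L]$ enter its interior. Impose the following conditions.
\begin{itemize}
\item The first of these steps satisfies the event of Lemma \ref{bridge}, and the second stays to the right of line $L-1$.
\item No excursion without steps meets $[1,L-1]\times[r,\pi-r]$.
\item The excursions without steps which avoid this rectangle produce no solid crossing of $[2,L-2]\times[h,\pi-h]$.
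\end{itemize}
Given $\mathcal G$, these conditions are independent, and the last has probability at least $1/2$. So they all hold with probability at least some $p=p(L,a_*)>0$. They exclude $A([2,L-2],h)$, since a continuum of $\Gamma_a$ in slab $[2,L-2]$ must then avoid the heights $r$ and $\pi-r$. The corresponding events are conditionally independent for plain slabs whose indices are congruent modulo $3$. Therefore
\begin{equation}\label{block}
P_a(A(n,h)\mid\mathcal G)\le(1-p)^{m/6}\quad\text{if at least $m/2$ of the $m$ slabs are plain.}
\end{equation}
Choose $\eta\le0.001$ such that $(1-p)^{1/(6L)}\le e^{-5\eta}$.

Call an excursion \emph{wide} if it visits at least $j_0$ of the lines. Let $G\in\mathcal G$ be the event that at least $(1-2\eta)m$ of our slabs are crossed by wide excursions. Lemma \ref{cover}, with $\theta=1-\eta$ and $\eps=\eta$, allows us to fix $j_0\ge1000$ so that
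\begin{equation}\label{PG}
P_a(G)\le Ce^{-(1-4\eta)n}.
\end{equation}
The set $W_k\cap[0,n]$ is covered by at most $2n/k+4$ of the intervals defining it. Hence $\{w_k\ge(1-\eta)n\}\subset G$ when $k$ and $n$ are large.

On $G\cap\{N\le1.01m\}$, all but $0.014m$ of the slabs are crossed by exactly one step, belonging to a wide excursion. If two adjacent slabs of this kind are crossed by different excursions, their common line is an extreme line of both excursions. Any two such lines are at least $j_0-1$ slabs apart. Thus at least $m/2$ slabs are plain, and the lemma follows from \eqref{steps}, \eqref{block} and \eqref{PG}.
\end{proof}

\subsection{Coupling}\label{sec:coupling}
A \emph{box} is a rectangle $R=[x,x']\times[r,\pi-r]$ with $0<r<1$. We write $\widehat R=[x-1,x'+1]\times[0,\pi]$.

\begin{lem}\label{circuit}
For small $\delta$ and all $t\ge0$, the following hold on the metric graph.
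\begin{itemize}
\item[(i)] Consider the free field in $[0,1]\times[0,\pi]$ with boundary values $t+1$ on the horizontal sides and $0$ on the vertical sides. With probability at least $ce^{-Ct^2}$, it exceeds $t$ along a path joining the horizontal sides.
\item[(ii)] With probability at least $c_Re^{-C_Rt^2}$, the free field in $\widehat R$ with zero boundary values exceeds $t$ along a circuit surrounding the $r/3$-neighborhood of $R$. The constants depend only on the dimensions of $R$.
\end{itemize}
\end{lem}
\begin{proof}
Let $f$ vanish on the boundary and have Dirichlet energy $\mathcal E(f)$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give $P(\phi-f\in H)\ge P(\phi\in H)^2e^{-\mathcal E(f)}$.

For (ii), fix an annulus compactly contained in the interior of $\widehat R$ and surrounding the $r/3$-neighborhood of $R$. With probability bounded below, a single loop of the soup contains a circuit around this annulus \cite{LT}. By Proposition \ref{iso}(i) and symmetry, $\phi$ is positive on such a circuit with probability bounded below. Now take $f$ to be $t$ times a smooth bump function equal to $1$ on the annulus.

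For (i), take a smooth function $0\le\chi\le1$ of the horizontal coordinate, supported in $(0,1)$ and equal to $1$ on $[1/3,2/3]$. Let $\chi^h$ be the harmonic extension of its boundary values. Then $\phi-t\chi^h$ is a free field with nonnegative boundary values, which are at least $1$ on the horizontal sides. With probability bounded below, one of its excursions joins these sides in the middle third, and the field is then positive along a crossing. Now take $f=t(\chi-\chi^h)$.
\end{proof}

Given finitely many boxes, mark each of them with probability $q$, independently of each other and of $\Xi_a$. Let $A^+(n)$ be the event that, for some $\eps>0$, the union of $I_\eps(\Gamma_a)$ and the marked boxes contains a continuum which meets lines $0$ and $n$.

\begin{prop}\label{field}
Let $t>0$ be subcritical and $n\ge6$.
\begin{itemize}
\item[(i)] Suppose that $t\le a_*$. For every box $R$ there is $q=q(R,a_*)\in(0,1)$ such that, for any family of horizontal translates of $R$ in slab $[3,n-1]$ at mutual distances at least $3$,
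\[
P_t(A(n))\le P_t(A^+(n))\le Ce^{-n}.
\]
\item[(ii)] Suppose that $t\le a_*$ and $r<1/10$. The $P_t$-probability that a solid continuum of width at least $8$ comes within distance $r$ of $\partial\St$ inside a given slab of length one is at most $C(\log(1/r))^{-1/2}$.
\item[(iii)] If $t\ge2$, then $P_1(A(n))\le\exp(Ct^2-ct^2n)$ with absolute constants $c,C$.
\end{itemize}
In (i) and (ii), the constant $C$ depends only on $a_*$.
\end{prop}

\begin{proof}
Put $a=t$ for (i) and (ii), and $a=1$ for (iii). Let $b=t+1$ and $\lambda=t-a\ge0$.

\smallskip
\emph{Step 1: the discrete model.} Let $\alpha$ be the part of the top and bottom of $\St_\delta$ lying over $[0,1]$. Apply Proposition \ref{iso} with $u=a+b\mathbf 1_\alpha$, and let $S_\delta$ be the closure of the set of points joined to $\alpha$ in $\{\phi>t\}$. By continuity, one may equally use $\{|\phi|>t\}$, which increases when paths are added.

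Since $(a+b)^2\ge a^2+b^2$, the excursion process contains two independent processes, with boundary values $a$ and $b\mathbf 1_\alpha$. Let $\Gamma^\delta$ be the trace of the first. Use the second, together with the loops, and keep only the paths inside slab $[0,1]$. By Lemma \ref{circuit}(i), these paths alone make $|\phi|>t$ along a path from top to bottom on an event $E_\delta$ of probability at least $ce^{-Ct^2}$.

Similarly, for each of our boxes $R_i$, the loops inside $\widehat R_i$ alone make $|\phi|>t$ along a circuit as in Lemma \ref{circuit}(ii) with probability at least some $q=q(R,a_*)$. After independent thinning, we obtain marks of probability exactly $q$ such that every marked box is surrounded by such a circuit. The set $\Gamma^\delta$, the event $E_\delta$ and the marks are independent.

\smallskip
\emph{Step 2: the size of $S_\delta$.} Let $\beta$ be the part of the top and bottom lying over a bounded interval in $[2,\infty)$. Let $Y=\sum_v(\phi(v)-a)$, where $v$ ranges over the interior neighbors of the vertices of $\beta$. Standard estimates of discrete harmonic measure give, for small $\delta$,
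\[
M_0:=EY\le Cb\,e^{-\operatorname{dist}(\alpha,\beta)}.
\]
By Proposition \ref{iso}(ii), given $S_\delta$ and the field on it, $Y$ is Gaussian with some mean $M$ and variance $\operatorname{Var}Y-\kappa$. Summing the difference of the two Green functions shows that
\[
\kappa=\sum_vP^v(\text{the path hits $S_\delta$, and its first visit to $\partial$ is in }\beta).
\]
Since $\phi-a\ge\lambda$ on $S_\delta$ and $\phi-a\ge0$ on $\partial$, we have $M\ge\lambda\kappa$. Computing $Ee^{\theta Y}$ with and without the conditioning gives
\[
Ee^{\theta M-\theta^2\kappa/2}=e^{\theta M_0},\qquad\theta\in\mathbb R.
\]
The choices $\theta=-x^{-1/2}$ and $\theta=\lambda$ yield
\begin{equation}\label{kappa}
P(\kappa\ge x)\le3M_0x^{-1/2},\qquad P(\kappa\ge x)\le e^{\lambda M_0-\lambda^2x/2}.
\end{equation}

The excursions from top to bottom within a slab of length one have mass at least $c$, and all of them meet $S_\delta$ if $S_\delta$ crosses that slab. Likewise, the excursions which go around a boundary point within a dyadic half-annulus have mass at least $c$, and all of them meet $S_\delta$ if $S_\delta$ crosses that half-annulus. Apply \eqref{kappa} with $\beta$ over $[n-2,n-1]$, $[2,5]$ and $[2,n-1]$, respectively. For small $\delta$ we obtain
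\begin{align}
P(S_\delta\text{ reaches line }n-1)&\le Cb\,e^{-n},\label{g1}\\
P\big(\operatorname{dist}(S_\delta,[3,4]\times\{0,\pi\})\le2r\big)&\le Cb\,(\log(1/r))^{-1/2},\label{g2}\\
P(S_\delta\text{ reaches line }n-1)&\le\exp(Cb\lambda-c\lambda^2n).\label{g3}
\end{align}

\smallskip
\emph{Step 3: the paths outside $S_\delta$.} Keep $\delta$ fixed and divide each edge into $j$ edges of conductance $j$. Let $V$ consist of $\partial$, the vertices joined to $\alpha$ by a path of vertices at which $|\phi|>t$, and the neighbors of the latter vertices. The value of $V$ is decided by $|\phi|$ on $V$. Hence Proposition \ref{iso}(iii) applies given $V$ and $|\phi|$ on $V$.

Almost surely, $t$ is neither a local minimum of $\phi$ inside an edge nor its value at an interior lattice point. Therefore $V\to S_\delta\cup\partial$ as $j\to\infty$. By continuity, $|\phi|\ge t/2$ on $V\setminus\partial$ for large $j$.

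Join $V\setminus\partial$ to $\alpha$ by a forest rooted in $\alpha$, each edge of which has an endpoint with $|\phi|>t$. It has $O(j)$ edges. Before the parity conditioning, their crossing numbers are independent Poisson variables with means at least $jt^2/2$. Given all the other pieces, the parity condition prescribes the parity of each of these variables. Its conditional probability is therefore $2^{-|V\setminus\partial|}(1+o(1))$, uniformly in the other pieces. So the conditioning changes the law of the other pieces by $o(1)$ in total variation.

Every vertex of $V$ with a neighbor outside $V$ has $|\phi|\le t$. Taking $j=j(\delta)$ large, we obtain a set $V_\delta$ and a trace $\widetilde\Gamma^\delta$ with the following properties. Given $V_\delta$, the set $\widetilde\Gamma^\delta$ is the trace of an excursion process off $V_\delta$ with constant boundary values $t$. With probability at least $1-\delta$, the set $V_\delta$ is within Hausdorff distance $\delta$ of $S_\delta\cup\partial$, and $\Gamma^\delta\subset\widetilde\Gamma^\delta$ outside the $\delta$-neighborhood of $V_\delta$.

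Now let $\delta\to0$ along a subsequence for which all these sets, the marks, the circuits, the closed regions they bound and the indicator of $E_\delta$ converge jointly in law. By Skorohod's representation we may assume almost sure convergence. We drop $\delta$ to denote the limits. By Proposition \ref{conv}, $\Gamma\cap\St$ has the law of $\Gamma_a$. Moreover, for each component $O$ of $\St\setminus S$ we have $\Gamma\cap O\subset\widetilde\Gamma\cap O$, and the latter has the conditional law of $\Gamma^O_t$. We claim that, almost surely,
\begin{equation}\label{absorb}
\text{every solid continuum of $\Gamma\cap\St$ which meets $S$ is contained in $S$.}
\end{equation}
Otherwise such a continuum $K$ has a point $z$ in some component $O$, while $K\not\subset O$. For every compact neighborhood $F\subset O$ of $z$, the component of $K\cap F$ containing $z$ reaches $\partial F$, and it is solid for $\widetilde\Gamma\cap O$. This contradicts the subcriticality of $t$.

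\smallskip
\emph{Step 4: conclusion.} On $E$, the set $S$ contains a continuum joining the top and bottom of slab $[0,1]$. By \eqref{absorb}, it then contains every solid continuum which crosses this slab. The event $E$ is independent of $\Gamma$ and of the marks, and $P(E)\ge ce^{-Ct^2}$. Thus (iii) follows from \eqref{g3}. In (ii), the continuum extends a distance at least $4$ to the left or to the right of its point near the boundary. By reflection and translation, we may take the direction to be left and the slab to be $[3,4]$. Then (ii) follows from \eqref{g2}.

For (i), suppose that $S$ meets a marked box $R_i$. For small $\delta$, the set $S_\delta$ then crosses the circuit around $R_i$, and hence contains it. So the limit $F_i$ of the regions bounded by these circuits satisfies $R_i\subset\operatorname{int}F_i$ and $\partial F_i\subset S$. Let $S^+$ be the union of $S$ and all such $F_i$. Then $\partial S^+\subset S$, and every marked box either lies in the interior of $S^+$ or is disjoint from $S^+$.

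On $E\cap A^+(n)$, let $Z$ be a continuum realizing $A^+(n)$. It meets $S$, and we claim that $Z\subset S^+$. If not, take a closed neighborhood $U$ of $S^+$ which does not contain $Z$ and which avoids the marked boxes disjoint from $S^+$. A component $Z'$ of $Z\cap U$ that meets $S^+$ reaches $\partial U$. The closure of a component of $Z'\setminus S^+$ is then a continuum which avoids all marked boxes, meets $\partial S^+$, and is not contained in $S$. This contradicts \eqref{absorb}. Hence $S^+$, and therefore $S$, has a point with real part at least $n$. Now (i) follows from \eqref{g1}.
\end{proof}

\subsection{Improving the exponent}

\begin{prop}\label{gain}
There exist $\gamma\in(0,1)$ and $C_1\ge1$, depending only on $a_*$, such that for all subcritical $t\le a_*$ and all $n$,
\[
P_t(A(n))\le C_1e^{-(1+\gamma)n}.
\]
\end{prop}
\begin{proof}
We may assume that $t>0$ and that $n$ is large. By Proposition \ref{field}(i), we can fix an integer $\ell_0$ with $P_t(A(\ell_0))\le1/4$. Take $\eta$ and $k_0$ from Lemma \ref{long}. We shall choose $k\ge\max(k_0,\ell_0)$, then $k'>k$, and then $r$. For an integer $x$, put
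\begin{gather*}
H_x=[x,x+\ell_0],\qquad J_x=[x-k-10,\,x+\ell_0+k+10],\\
R_x=[x-k-1,\,x+\ell_0+k+1]\times[r,\pi-r].
\end{gather*}
Call $x$ \emph{free} if $J_x\subset[0,n]$, no excursion of width greater than $k$ meets slab $H_x$, and none of width greater than $k'$ meets slab $J_x$. The components of $W_k$ and $W_{k'}$ are longer than $k$ and $k'$, respectively. So if $w_k<(1-\eta)n$, the number of free integers is at least
\[
\eta n-C\ell_0n/k-Ckn/k'-Ck.
\]
Fix $k$ and $k'$ so that this exceeds $\eta n/2$ for large $n$. Let $\Lambda=|J_0|+k'+1$ and $g=\eta n/(4\Lambda)$. Then some residue class modulo $\Lambda$ contains at least $2g$ free integers. Fix a residue class, and from now on consider only those $x$ in it with $J_x\subset[0,n]$.

Let $\zeta_x$ be the set of excursions of width at most $k$ which meet slab $H_x$. Let $\mathcal F$ be generated by the excursions that belong to no $\zeta_x$. Let $T_x$ be the event that the excursions of width at most $k'$ have a solid continuum of width at least $8$ in slab $J_x$ which comes within distance $r$ of $\partial\St$. Put
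\[
T^*_x=T_x\cup\{P_t(T_x\mid\mathcal F)>1/2\}.
\]
By \eqref{local}, $T^*_x$ depends only on the excursions of width at most $k'$ which meet slab $J_x$. These events are therefore independent. Also $P_t(T_x^*)\le3P_t(T_x)$, which tends to $0$ with $r$ by Proposition \ref{field}(ii). Fix $r$ so small that
\begin{equation}\label{fewT}
P_t(\text{at least $g$ of the events $T^*_x$ occur})\le e^{-2n}.
\end{equation}

Call $x$ \emph{good} if it is free and $T_x^*$ fails. Let $\mathcal H$ be generated by $\mathcal F$, the set of good integers, and the $\zeta_x$ for which $x$ is not good. Given $\mathcal H$, the remaining $\zeta_x$ are independent, and each has its original law conditioned on an event of probability at least $1/2$. If $A(n)$ occurs and $x$ is good, then $\zeta_x$ alone produces a solid crossing of slab $H_x$. Consequently,
\begin{equation}\label{half}
P_t(A(n)\mid\mathcal H)\le2^{-g}\quad\text{on the event $G$ that at least $g$ integers are good.}
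\end{equation}

Mark the boxes $R_x$ with the probability $q$ of Proposition \ref{field}(i). We claim that
\begin{equation}\label{enh}
P_t(A^+(n)\mid\mathcal H)\ge P_t(A(n)\mid\mathcal H)^{1-q}.
\end{equation}
It suffices to use the marks of good boxes. Let $x$ be good, and suppose that a continuum $Z$ realizes $A^+(n)$, with $\eps<1$, while $R_x$ is unmarked. A point of $Z$ in the slab spanned by $R_x$ belongs to a subcontinuum of $Z$ of width at least $8$ in slab $J_x$. This subcontinuum meets no marked box, so it is solid. Since $x$ is free and $T_x$ fails, the point lies in $R_x$. Thus $Z\setminus R_x$ is at distance at least $1$ from any possible excursion of $\zeta_x$. It follows that once $R_x$ is marked, $Z\cup R_x$ realizes $A^+(n)$ \emph{whatever the value of $\zeta_x$}.

Now enumerate the good integers, and work conditionally on $\mathcal H$. Let $f_j$ be the probability of $A^+(n)$ given the sets $\zeta_x$ and the marks of all but the first $j$ of them. Let $f^0_j$ be the same probability with the first $j$ marks erased. We show by induction that $f_j\ge(f^0_j)^{1-q}$. For $j=0$ both sides are the same indicator.

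For the inductive step, fix the later variables. Let $M$ be the essential supremum of $f^0_{j-1}$ over the $j$th set $\zeta_x$ when the $j$th box is unmarked; we may assume $M>0$. When that box is marked, $f^0_{j-1}\ge M$ by what we have just shown. When it is unmarked, $(f^0_{j-1})^{1-q}\ge M^{-q}f^0_{j-1}$. Averaging, and using the inequality of arithmetic and geometric means, we get
\[
f_j\ge M^{1-q}\big((1-q)f^0_j/M+q\big)\ge(f^0_j)^{1-q}.
\]
This proves \eqref{enh}.

By \eqref{half}, \eqref{enh} and Proposition \ref{field}(i),
\[
2^{qg}P_t(A(n)\cap G)\le P_t(A^+(n))\le Ce^{-n}.
\]
Summing over the residue classes, and using \eqref{fewT} and Lemma \ref{long}, we conclude that
\[
P_t(A(n))\le Ce^{-(1+\eta)n}+\Lambda\big(e^{-2n}+C2^{-qg}e^{-n}\big).
\]
Since $g$ is a positive multiple of $n$, and all choices depended only on $a_*$, the proposition follows.
\end{proof}

\subsection{Increasing the intensity}
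We first show that an exponent larger than $1$ can be verified at bounded lengths.

\begin{lem}\label{finite}
Given $C_2\ge1$ and $\gamma\in(0,1)$, there exist $L_1$, $\gamma'>0$ and $C_3$ with the following property. If $a\le a_*$, $h\in[0,1]$ and
\begin{equation}\label{hyp}
P_a(A(\ell,h))\le C_2e^{-(1+\gamma)\ell}\quad\text{for }\ell=1,\dots,L_1,
\end{equation}
then $P_a(A(n,h))\le C_3e^{-(1+\gamma')n}$ for all $n$.
\end{lem}
\begin{proof}
Choose an integer $\ell_0$ with $C_2e^{-\ell_0}\le1/2$, and take $\eta$ and $k_0$ from Lemma \ref{long}. Let $k\ge k_0$ be as in Lemma \ref{cover}, with $C_0=C_2$ and $\eps=1-\theta=\gamma\eta/8$. Finally choose $L_1\ge\ell_0$ such that
\[
C_2e^{-(1+\gamma)L_1}\le e^{-(1+\gamma/2)(L_1+k+1)}.
\]

For the excursions of width at most $k$, solid crossings of slabs at mutual distances greater than $k$ are independent, by \eqref{local}. Divide an interval of integer length $\ell$ into blocks of length $L_1$ separated by gaps of length $k+1$, allowing a shorter last block. Then \eqref{hyp} shows that these excursions produce a solid crossing of $[0,\ell]\times[h,\pi-h]$ with probability at most $C_2e^{-(1+\gamma/2)\ell}$.

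Condition on the excursions of width greater than $k$. The set $[0,n]\setminus W_k$ has at most $N_k+1$ components, at mutual distances greater than $k$. On $\{w_k<(1-\eta)n\}$, the conditional probability of $A(n,h)$ is therefore at most
\[
C_2^{N_k+1}e^{-(1+\gamma/2)(n-w_k)}\le C_2^{N_k+1}e^{\theta w_k}e^{-(1+3\gamma\eta/8)n}.
\]
The expectation of the right side is at most $C_2e^{-(1+\gamma\eta/4)n}$. Lemma \ref{long} takes care of the complementary event.
\end{proof}

Increasing $a$ adds infinitely many small excursions near $\partial\St$, so it is not clear that $P_a(A(\ell))$ is continuous in $a$. The parameter $h$ was introduced to deal with this.

\begin{proof}[Proof of Proposition \ref{goal}]
Suppose that the supremum $s\ge0$ of the subcritical values is finite, and put $a_*=s+1$. Take $C_1$ and $\gamma$ from Proposition \ref{gain}, and apply Lemma \ref{finite} with $C_2=3C_1$. Write $h_m=e^{-m}$.

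We first claim that if $a\le a_*$, $m\ge6$ and \eqref{hyp} holds with $h=h_m$, then
\begin{equation}\label{incr}
P_a(A(\ell,h_{m+1}))\le P_a(A(\ell,h_m))+C_4e^{-\gamma'm},\qquad 1\le\ell\le L_1,
\end{equation}
where $C_4$ does not depend on $a$ or $m$. On the difference of the two events, there is a solid continuum of diameter at least $1$ in $[0,\ell]\times[h_{m+1},\pi-h_{m+1}]$ which comes within $2h_m$ of one of $CL_1e^m$ fixed boundary points. By symmetry, suppose that this point is $0$. A subcontinuum $K$ crosses the half-annulus $\{2h_m\le|z|\le1/12\}$ and stays inside it.

The map $F(z)=\log(e^z-1)$ is a conformal automorphism of $\St$. On $K$ we have
\[
|z|/2\le|e^z-1|\le2|z|,\qquad \sin\operatorname{Im}F(z)\ge\frac{\operatorname{Im}z}{4|z|}\ge3h_{m+1}\ge h_m .
\]
So $F(K)$ crosses a fixed slab of length $m-5$ and stays at distance at least $h_m$ from $\partial\St$. By conformal invariance and Lemma \ref{finite}, this has probability at most $C_3e^{-(1+\gamma')(m-5)}$. Summing over the boundary points proves \eqref{incr}.

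Fix $m_0\ge6$ with $C_4\sum_{m\ge m_0}e^{-\gamma'm}\le e^{-2L_1}$. For $\ell\le L_1$, the event $A(\ell,h_{m_0})$ depends only on the excursions that meet a fixed compact subset of $\St$. Its probability is therefore continuous in $a$. At $a=s$ it is at most $C_1e^{-(1+\gamma)\ell}$: this follows from Proposition \ref{gain} if $s>0$, and is trivial if $s=0$. Hence there is $a\in(s,a_*)$ such that
\[
P_a(A(\ell,h_{m_0}))\le2C_1e^{-(1+\gamma)\ell},\qquad1\le\ell\le L_1.
\]
By \eqref{incr} and induction, \eqref{hyp} holds for this $a$ with $h=h_m$, for every $m\ge m_0$. Letting $m\to\infty$ in Lemma \ref{finite}, we get $P_a(A(n))\le C_3e^{-(1+\gamma')n}$ for all $n$.

In particular, the solid continua that meet a given compact set almost surely stay in a bounded slab. Repeat the union bound above, with $1/12$ replaced by a smaller radius if necessary. It shows that the probability that one of them comes within $h_m$ of a given bounded part of $\partial\St$ is $O(e^{-\gamma'm})$. Thus $a$ is subcritical, contrary to $a>s$.
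\end{proof}

\section{Proof of Main Theorem}

\subsection{Absence of solid continua}

\begin{prop}\label{regular}
With probability one, $\T$ is finitely ramified.
\end{prop}
\begin{proof}
By Proposition \ref{goal}, we may let $t\to\infty$ in Proposition \ref{field}(iii). This gives an $n$ such that
\begin{equation}\label{zero}
P_1(A(n))=0.
\end{equation}

Suppose that $\T$ has a solid continuum $K$ with positive probability. Passing to a subcontinuum, we may assume that $K$ avoids the starting points. Take a rational point $z_0$ just below a lowest point of $K$. Then $K$ lies in the half-plane $D=\{\operatorname{Im}z>\operatorname{Im}z_0\}$ and crosses $\{\rho\le|z-z_0|\le\rho e^n\}$ for some rational $\rho>0$.

The times that the paths spend in a small closed neighborhood of $K$ can be covered by finitely many closed rational intervals in $(0,1]$, disjoint for each path, during which the paths stay in $D$. The continuum $K$ is solid for the union of these pieces. By countability, we can fix $z_0$, $\rho$ and the intervals, say $j$ in number, so that all this happens with positive probability.

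On the event that they stay in $D$, the joint law of the $j$ pieces is absolutely continuous with respect to that of independent killed Brownian paths in $D$ started from Lebesgue measure. Under $\mu_D$, the part of an excursion after time $1$ is a killed Brownian path started from a positive density. Hence the $j$-tuples of excursions whose union has a solid continuum crossing the half-annulus have positive $\mu_D^{\otimes j}$-measure. By Mecke's formula, $\Xi^D_1$ contains such a tuple with positive probability. Applying the map $z\mapsto\log((z-z_0)/\rho)$, we contradict \eqref{zero}. Lemma \ref{menger} completes the proof.
\end{proof}

\subsection{Separating points}
A \emph{crossing} of an annulus is a piece of one of the paths which joins the two boundary circles and otherwise stays in the open annulus.

\begin{lem}\label{arms}
With probability one, there is no point $p$ with the following property: there are four nonconstant pieces of the paths, whose time intervals have disjoint interiors when they come from the same path, each starting or ending at $p$, which can be divided into two nonempty groups meeting only at $p$.
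\end{lem}
\begin{proof}
This is the usual first moment argument; compare \cite{BL}. We may suppose that $p$ lies in a fixed square and that each piece reaches distance $2\rho$ from $p$, for a fixed $\rho>0$. For every small $\eps$, one of $C\eps^{-2}$ fixed points $x$ then has the property that the annulus $\{\eps<|z-x|<\rho\}$ has four crossings, divided into two nonempty disjoint groups.

From the outer circle, a Brownian motion avoids the inner circle for a unit of time with probability at least $c/\log(1/\eps)$. So, up to an error smaller than any power of $\eps$, we need only consider the first $\log^3(1/\eps)$ crossings of each path, run for all time.

Given their endpoints, the crossings are independent excursions across the annulus. Orient them outwards, and keep the part of each from radius $2\eps$ to radius $\rho/2$, using first hitting times. By the Harnack inequality, this part has density at most $C\log(1/\eps)$ with respect to a Brownian motion from the same starting point. By Proposition \ref{exponents}, the total probability is at most $\eps^{-2+\min\{\xi(1,3),\xi(2,2)\}-o(1)}$, which tends to $0$.
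\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We work on the events of Proposition \ref{regular} and Lemma \ref{arms}. Let $z\in\T$, and let $U$ be an open neighborhood of $z$ in $\T$ of diameter less than $\eps$ with finite boundary. Apply Proposition \ref{sep} to $\overline U$ and $(\T\setminus U)\cup\{w:|w-z|\ge2\eps\}$, with $z'$ far away. We obtain
\begin{equation}\label{jordan}
\text{a Jordan curve $J$ surrounding $z$, within distance $2\eps$ of $z$, with $J\cap\T$ finite.}
\end{equation}
For small $\eps$, the curve $J$ avoids the starting and ending points of the paths. Each component of $J\setminus\T$ lies in a hole, so every point of $J\cap\T$ is on the boundary of a hole.

Let $U'$ consist of the points of $\T$ inside $J$, together with the points of $J\cap\T$ at which $\T$ does not accumulate from outside $J$. Then $U'$ is an open neighborhood of $z$ in $\T$. Its boundary consists of the points $p\in J\cap\T$ at which $\T$ accumulates from both sides. These are local cut points, and it remains to show that they are simple.

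Take a disc around such a point $p$ which contains no other point of $J\cap\T$. An \emph{arm} is a piece of a path in this disc which starts or ends at $p$ and does not otherwise visit $p$. Apart from $p$, each arm lies on one side of $J$. Both sides contain an arm. Indeed, take points of $\T$ converging to $p$ from a given side. Along a subsequence, they are visited by the same path at times converging to a visit to $p$. Following the path from one of these times towards the limiting time, until it reaches $p$, gives an arm.

If $p$ were multiple, there would be at least four arms with nonoverlapping time intervals. Each path visiting $p$ gives one before its first visit and one after its last, and a path visiting $p$ twice gives two more in between. After shortening, we could choose four such arms, not all on the same side of $J$. This contradicts Lemma \ref{arms}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
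A connected subset of $\T$ with more than one point meets the boundary of every sufficiently small neighborhood of any of its points. By Theorem \ref{main}, it therefore contains a simple point on the boundary of a hole. This gives (ii) and (iii).

For (i), note that \eqref{jordan} also holds for $z\notin\T$, with $J$ a small circle. Cover a path from $x$ to $y$ in $D$ by finitely many Jordan domains which meet the path, have closures in $D$, have diameters less than $\operatorname{dist}(\{x,y\},\T)$, and whose boundaries meet $\T$ in finite sets. We may assume that none of them contains another. Then any two which intersect have intersecting boundaries, so the union of the boundaries is connected.

Join $x$ and $y$ to this union by segments in the closures of domains containing them. These segments avoid $\T$. The resulting set is a connected finite union of arcs in $D$ which meets $\T$ in finitely many points. It contains a Jordan arc from $x$ to $y$. Consecutive holes visited by this arc share a boundary point, so the graph of holes is connected.
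\end{proof}

\begin{rem}
The proof gives no bound on the tail of the number of points needed to separate two given sets. We also do not address the corresponding statement for simple random walk, namely that sets at distance $\eps\sqrt n$ in the trace of $n$ steps can be separated by a tight number of edges.
\end{rem}

\end{document}
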